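\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\cs}{\mathfrak{c}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global controllability in ideal polytropic gases]{Global boundary controllability of BV flows in ideal polytropic gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a one-dimensional flow of an ideal polytropic gas can be brought to a constant state by acting at the two ends of an interval. Earlier results for entropy solutions of the Euler system require data of small variation. We remove this restriction and ask only that the data admit a BV solution for some short time. Every such datum can be driven to a constant state in an arbitrarily short time, in the Lagrangian frame if $1<\gamma<\frac53$, and in the Eulerian frame if $1<\gamma<2$. In the latter case any prescribed constant state can be reached in finite time. We also treat isentropic flow. The controls send in strong shocks, modulated so that every reflected wave is a rarefaction. The values $\frac53$ and $2$ come from exact formulas for these reflected waves.
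\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This article concerns exact boundary controllability for the one-dimensional Euler equations of an ideal polytropic gas, in the class of entropy solutions of bounded variation. Given a state $U_0$ on an interval $[0,L]$, one looks for a solution on $[0,L]\times[0,T]$ which starts from $U_0$ and is constant at time $T$. No boundary conditions are prescribed: the values of the solution at the two ends are the controls. The problem is \emph{local} if $U_0$ is assumed to be a small BV perturbation of a constant, and \emph{global} otherwise. We treat the global problem.

\begin{remark}
The two usual frames give different control problems. In the Lagrangian frame a fixed mass of gas is enclosed between two pistons, and its entropy can only be made uniform by shocks. In the Eulerian frame the gas may flow in and out of the interval.
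\end{remark}

For classical solutions the local theory goes back to Cirin\`a \cite{ci} and Li and Rao \cite{lr}. For entropy solutions, attainable states were studied by Ancona and Marson \cite{am} for scalar laws, and by Ancona and Coclite \cite{ac} for Temple systems. Bressan and Coclite \cite{bc} showed that for some $2\times2$ systems no constant state can be reached by solutions of small variation, because a dense set of shocks keeps reproducing itself. Li and Yu \cite{ly2} obtained local results in the presence of linear degeneracy. The results closest to ours are due to Glass. He proved local controllability to constant states for isentropic flow \cite{gl1}, and then for the full Euler system \cite{gl2}: for all $\gamma>1$ in the Eulerian frame, and for $\gamma<\frac53$ in the Lagrangian frame. His proofs use front tracking and require small variation. To our knowledge no result for large BV data was available for the Euler system, isentropic or not. One obstacle is the lack of a BV bound for the uncontrolled flow beyond a short time; see \cite{br}.

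Our objective is to show that short-time existence is all that is needed. We cross the interval with a shock so fast that the gas ahead of it has almost no time to evolve. The strength of this shock is increased along the way by compression waves that reach it from behind. Whether this helps depends on the type of the wave that is reflected when a compression overtakes a shock.

This type was determined, for all strengths, by Chen, Endres and Jenssen \cite{cej}, following von Neumann and Chang and Hsiao \cite{ch}. The key idea in \cite{cej} is to parametrize waves by pressure ratios, so that the outcome of an interaction is independent of the underlying state and the transitions between outcomes can be computed exactly. In particular, a weak shock overtaking a sufficiently strong one reflects a rarefaction precisely when $\gamma<2$. We use the differential form of this fact, in the same parametrization. By compressing hard enough we make all the waves left behind the shock rarefactions, and we make the entropy monotone.

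Three further arguments turn this into a proof.
\begin{itemize}
\item With these signs the flow behind the shock can be constructed without any further shock, for data of any size, and it becomes static in finite time (Section \ref{sec:sweep}).
\item The required compression depends on the variation of the data along the shock, and it in turn changes the path of the shock. A volume preservation argument shows that some path has bounded strength (Section \ref{sec:first}).
\item Further strong shocks contract the remaining entropy variation geometrically. When $\gamma<\frac53$, one shock of moderate strength then removes it (Section \ref{sec:rest}).
\end{itemize}

Some ingredients are borrowed. Sweeping the domain with a shock, and using waves sent from the boundary to cancel unwanted shocks and contacts at that front, is the idea of Glass \cite{gl1,gl2}. It is an instance of Coron's return method \cite{co}. Exchanging the roles of $x$ and $t$ is standard for classical solutions \cite{ci,lr}, and was used for variable entropy by Temple and Young \cite{ty}. The Riccati equations and the amplitude bound in Section \ref{sec:sweep} are versions of those of Lax \cite{lax}, Chen \cite{chen}, and Chen, Young and Zhang \cite{cyz}.

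Section \ref{sec:bg} recalls the equations and the shock curves, and Section \ref{sec:results} states the results. Sections \ref{sec:sweep}--\ref{sec:rest} treat the Lagrangian frame, Section \ref{sec:euler} the Eulerian frame, and Section \ref{sec:isen} isentropic flow. The computations for the auxiliary functions are gathered in Section \ref{sec:aux}.

\section{The Euler system, shock curves, and BV solutions}\label{sec:bg}
\subsection{The Euler system for an ideal gas}
Let $U=(\tau,u,p)$ consist of specific volume, velocity and pressure, with $\tau,p>0$, and let $\gamma>1$. In terms of the mass coordinate $x$ the equations are
\begin{equation}\label{euler}
Q(U)_t+F(U)_x=0,\qquad
Q=\Big(\tau,\ u,\ \frac{p\tau}{\gamma-1}+\frac{u^2}{2}\Big),\quad F=(-u,\ p,\ pu).
\end{equation}
We set
\[
a=\frac{\gamma-1}{\gamma+1},\qquad \zeta=\frac{\gamma-1}{2\gamma},\qquad s=\log\tau+\frac1\gamma\log p,
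\]
so that $s$ is a multiple of the specific entropy. The Lagrangian and Eulerian sound speeds are
\[
c=\sqrt{\gamma p/\tau}=\sqrt\gamma\,p^{1-\zeta}e^{-s/2},\qquad \cs=c\tau .
\]
We also use $\Pi=\frac{2}{\gamma-1}\cs$, which satisfies
\begin{equation}\label{dPi}
d\Pi=\frac{dp}{c}+\frac{\Pi}{2}\,ds .
\end{equation}
The Eulerian position $y$ is defined by $y_x=\tau$, $y_t=u$. When $\tau$ is bounded above and below, $(x,t)\mapsto(y,t)$ is bi-Lipschitz, and it carries bounded entropy solutions of \eqref{euler} to those of the Eulerian equations and back \cite{wa}.

\subsection{Shock curves}
Consider a forward shock with the state $U_+$ ahead of it and the state $U$ behind it. With $f=p/p_+>1$ we have (see \cite{cej})
\begin{equation}\label{shock}
\tau=\phi(f)\tau_+,\qquad u=u_++\sqrt{p_+\tau_+}\,\psi(f),\qquad s=s_++\sigma(f),
\end{equation}
where
\[
\phi(f)=\frac{1+af}{f+a},\qquad \psi(f)=\frac{\sqrt{1-a}\,(f-1)}{\sqrt{f+a}},\qquad
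\sigma(f)=\log\phi(f)+\frac1\gamma\log f .
\]
The shock speed $W=dx/dt$ satisfies
\begin{equation}\label{speed}
W^2=\frac{(f+a)\,p_+}{(1-a)\,\tau_+}=\frac{f+a}{1+a}\,c_+^2,\qquad c_+<W<c .
\end{equation}
Differentiating \eqref{shock} along a smooth family of shocks gives
\begin{equation}\label{lin}
\begin{gathered}
\frac{p'}{p}=\frac{f'}{f}+\frac{p_+'}{p_+},\qquad s'=E(f)\frac{f'}{f}+s_+',\\
\frac{c\,u'}{p}=A(f)\frac{f'}{f}+B(f)\frac{(p_+\tau_+)'}{p_+\tau_+}+\frac cp\,u_+' .
\end{gathered}
\end{equation}
The functions $A$, $B$, $E$ depend only on $f$ and $\gamma$ and are given in Section \ref{sec:aux}.

\subsection{BV solutions and local solvability}
A \emph{BV solution} on $I\times[0,T]$, where $I$ is an interval, is a function $U\in C([0,T];L^1_{\rm loc}(I))$ with the following properties. Its values lie in a compact subset of $\{\tau,p>0\}$, the total variation of $U(\cdot,t)$ is bounded uniformly in $t$, and \eqref{euler} and $s_t\ge0$ hold in the interior in the sense of distributions. Such a function is locally of bounded variation in $(x,t)$. BV solutions in the Eulerian frame are defined in the same way.

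We say that $U_0$ can be \emph{driven} to $U_1$ in time $T$ if some BV solution on $[0,L]\times[0,T]$ equals $U_0$ at $t=0$ and $U_1$ at $t=T$. A state is \emph{static} if $p$ and $u$ are constant, with $s=s(x)$ arbitrary. Static states are stationary solutions of \eqref{euler}.

A datum $U_0$ on $[0,L]$ is \emph{locally solvable} if it is the initial value of a BV solution on $[0,L]\times[0,T_0]$ for some $T_0>0$. It is \emph{locally solvable on the line} if this solution is the restriction of a BV solution on $\RR\times[0,T_0]$ which is constant near $-\infty$ and near $+\infty$.

These conditions do not restrict the total variation. By Glimm's theorem \cite{gli} and finite speed of propagation, both hold for every continuous BV datum with $\tau,p>0$, and for every BV datum whose jumps are small enough. Schochet \cite{sch} and Lewicka \cite{lew} showed that large jumps are allowed if their Riemann solutions satisfy a linearized stability condition. For the values $\gamma<2$ considered here, every vacuum-free Riemann solution satisfies it unless $\gamma$ is very close to $1$; the range $1.06\le\gamma<2$ is covered. For isentropic flow every vacuum-free Riemann solution is allowed. These facts describe the scope of our theorems and are not used in the proofs.

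\section{Summary of results}\label{sec:results}

\begin{theorem}[Lagrangian frame]\label{thmL}
Let $U_0$ be locally solvable on $[0,L]$, and let $T>0$.
\begin{itemize}
\item[(i)] If $1<\gamma<2$, then $U_0$ can be driven in time $T$ to a static state whose entropy is nondecreasing in $x$.
\item[(ii)] For any $\varepsilon>0$, the state in (i) can be chosen so that its entropy varies by less than $\varepsilon$.
\item[(iii)] If $1<\gamma<\frac53$, then $U_0$ can be driven in time $T$ to a constant state.
\item[(iv)] If $1<\gamma<\frac53$, there is a number $s_*$ such that $U_0$ can be driven in finite time to every constant state with entropy at least $s_*$.
\end{itemize}
\end{theorem}

The hypothesis of Theorem \ref{thmL} is plainly necessary. Thus, for $\gamma<\frac53$, a datum can be driven to a constant state if and only if it is locally solvable. Some lower bound on the entropy is unavoidable in (iv), since $s_t\ge0$.

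\begin{theorem}[Eulerian frame]\label{thmE}
Let $1<\gamma<2$, and let $U_0$, given for $0\le y\le L$, be locally solvable on the line. Then, in the Eulerian frame:
\begin{itemize}
\item[(i)] for every $T>0$, $U_0$ can be driven in time $T$ to a constant state;
\item[(ii)] $U_0$ can be driven in finite time to every constant state.
\end{itemize}
\end{theorem}

For isentropic flow we have $p=\tau^{-\gamma}$, only the first two equations in \eqref{euler} are kept, and $s_t\geq 0$ is replaced by the energy inequality. The Eulerian case $\gamma=2$ is the shallow water system.

\begin{theorem}[Isentropic flow]\label{thmI}
Conclusions (i) and (ii) of Theorem \ref{thmE} hold for isentropic flow in the following cases:
\begin{itemize}
\item in the Lagrangian frame, for $\gamma>1$ and locally solvable data;
\item in the Eulerian frame, for $1<\gamma<3$ and data that are locally solvable on the line.
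\end{itemize}
\end{theorem}

\begin{remark}
Our controls are large even when the data are small, whereas the local constructions of \cite{gl1,gl2} can be carried out with small variation. We do not decide whether Theorem \ref{thmL} (iii) holds for $\gamma\ge\frac53$, or Theorem \ref{thmE} for $\gamma\ge2$. Section \ref{sec:aux} shows that the signs we rely on fail in exactly these ranges.
\end{remark}

\section{Proof of Theorem \ref{thmL}: setup}\label{sec:sweep}
We first construct the flow behind a shock from its values on the shock. Fix $\ell>0$. A \emph{sweep} consists of a smooth curve $t=\theta(x)$, $x\in\RR$, with speed $W=1/\theta'>0$, and of smooth values $\hat U(x)$ along it. We require that $W$ and $\hat U$ are constant for $x\le-\ell$ and for $x\ge\ell$, and that
\begin{equation}\label{sweep}
W<\hat c,\qquad \hat c\,\hat u'\ge|\hat p'|,\qquad \hat s'\ge0 .
\end{equation}
The middle condition says that the forward waves arriving at the curve are compressive and that the backward waves leaving it are rarefactive. We write
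\[
D=\{t\ge\theta(x)\},\qquad W_0=\min W,\qquad v=\hat s(\ell)-\hat s(-\ell).
\]

\begin{proposition}\label{propsweep}
For every sweep there is a smooth solution of \eqref{euler} on $D$, with $s=\hat s(x)$, which equals $\hat U$ on $\del D$. It satisfies:
\begin{itemize}
\item[(a)] $p_x\le0$ and $c|u_x|\le|p_x|$;
\item[(b)] $p\ge\min\hat p$, $\ c>W_0$, and $|u|+\Pi\le e^{v/2}\max(|\hat u|+\hat\Pi)$;
\item[(c)] $(p,u)=(\hat p(\ell),\hat u(\ell))$ at all points of $D$ with $x\ge-\ell$ and $t\ge\theta(-\ell)+4\ell/W_0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{1. Evolution in $x$.} For smooth flow with $s=\hat s(x)$, system \eqref{euler} is equivalent to
\begin{equation}\label{side}
p_x+u_t=0,\qquad u_x+c^{-2}p_t=0,\qquad c=c(p,\hat s(x)).
\end{equation}
We solve \eqref{side} for decreasing $x$, starting from the constant solution on $D\cap\{x\ge\ell\}$. The characteristics are $dt/dx=\pm1/c$. Since $\theta'>1/\hat c$, both families enter $D$ through $\del D$ as $x$ decreases, so both $p$ and $u$ are to be prescribed there.

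The classical theory \cite{ly1} gives a smooth solution for $x>x_0$. It continues beyond $x_0$ provided $p$ stays in a compact subset of $(0,\infty)$ and $u$, $p_t$, $u_t$ stay bounded. By finite speed of propagation, $(p,u)$ is constant for large $t$ on each bounded range of $x$. Every characteristic, followed to the right, ends on $\del D$.

\emph{2. Signs of the derivatives.} Put $\beta=1-\zeta$ and $D_\pm=\del_t\pm c\,\del_x$. From \eqref{side} and its $t$-derivative we get
\[
D_\pm p=p_t\mp cu_t,\qquad \frac{D_\pm c}{c}=\frac{\beta D_\pm p}{p}\mp\frac{c\,\hat s'}{2},\qquad
D_\pm(p_t\pm cu_t)=\frac{2\beta p_t^2}{p}\pm u_tD_\pm c .
\]
Define
\[
Y=p^{-3\beta/2}(cu_t+p_t),\qquad Z=p^{-3\beta/2}(cu_t-p_t),\qquad k=\frac{\beta\, p^{3\beta/2-1}}{2c}>0 .
\]
The identities above then give
\begin{equation}\label{riccati}
-\frac{dY}{dx}=-kY^2+\frac{\hat s'}{4}(Y+Z),\qquad
-\frac{dZ}{dx}=-kZ^2+\frac{\hat s'}{4}(Y+Z),
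\end{equation}
where $Y$ is differentiated along $dt/dx=1/c$ and $Z$ along $dt/dx=-1/c$. On $\del D$ we have $\hat p'=-u_t+p_t/W$ and $\hat u'=-p_t/c^2+u_t/W$. Hence
\[
\hat c\,\hat u'\pm\hat p'=\Big(\frac1W\mp\frac1{\hat c}\Big)(cu_t\pm p_t),
\]
and \eqref{sweep} shows that $Y,Z\ge0$ on $\del D$.

Regard \eqref{riccati} as a linear system in which $kY$ and $kZ$ are given coefficients. Its off-diagonal coefficients $\hat s'/4$ are nonnegative, so $Y,Z\ge0$ throughout. Dropping the quadratic terms and using Gronwall's inequality, we obtain
\begin{equation}\label{YZ}
0\le Y,Z\le e^{v/2}\max_{\del D}\max(Y,Z).
\end{equation}
In particular $cu_t\ge|p_t|$, which by \eqref{side} is (a).

\emph{3. Amplitude bounds.} From $(x,t)\in D$ move horizontally to the right, up to the point of $\del D$ with abscissa $x'\ge x$. By (a), $p(x,t)\ge\hat p(x')$. Also $\hat s(x)\le\hat s(x')$, and therefore $c(x,t)\ge\hat c(x')>W_0$.

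By \eqref{dPi} and \eqref{side},
\begin{equation}\label{invariants}
\frac{d}{dx}(u\pm\Pi)=\pm\frac{\Pi}{2}\,\hat s'\qquad\text{along}\quad \frac{dt}{dx}=\pm\frac1c .
\end{equation}
Since $\max(|u+\Pi|,|u-\Pi|)=|u|+\Pi$, Gronwall's inequality gives the last bound in (b). Together with \eqref{YZ}, these bounds show that the solution extends to all of $D$.

\emph{4. The final state.} Constant $(p,u)$ solve \eqref{side} for any $\hat s$. By uniqueness, $(p,u)=(\hat p(\ell),\hat u(\ell))$ in the domain of determinacy of the half-line $\{x=\ell,\ t\ge\theta(\ell)\}$. For $x\le\ell$ this domain contains the points with $t\ge\theta(\ell)+(\ell-x)/W_0$. Since $\theta(\ell)\le\theta(-\ell)+2\ell/W_0$, (c) follows.
\end{proof}

By (a) and (b), the range of $U$ and its variation in $x$ are controlled by $W_0$ and the range of $\hat U$. No bound on the derivatives of $\hat U$ is involved. This is what allows us to pass to rough data.

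\section{Proof of Theorem \ref{thmL} part (i)}\label{sec:first}
Let $\gamma<2$, and let $V$ be a BV solution on $I\times[0,T_0]$. For Theorem \ref{thmL} we take $I=[0,L]$ and extend $V$ by a constant state for $x\notin I$. For later use we also allow $I=\RR$, with $V$ constant near $\pm\infty$. In both cases we extend $V$ to $t\notin[0,T_0]$ by its initial and final values. We choose $\ell$ so large that $V$ is constant for $x\le-\ell+1$ and for $x\ge\ell-1$.

Fix $h>0$ with $4h\le\min(T_0,T)$. Let $\omega_\nu$ be a standard mollifier in $(x,t)$, with radius $\nu<\min(h/4,1)$. Let $\chi\ge0$ be a smooth function supported in $(-\ell,\ell)$ with $\int\chi=1$. Mollifying the variables $(\tau,u,p)$, we set
\[
V^\nu=V*\omega_\nu,\qquad \mu^\nu=\big(|V_x|+|V_t|\big)*\omega_\nu+\chi(x),
\]
where $|V_x|$ and $|V_t|$ are total variation measures. (The term $\chi$ is needed only in Section \ref{sec:euler}.) Then $\mu^\nu$ is smooth, vanishes for $|x|\ge\ell$, and dominates $|V^\nu_x|+|V^\nu_t|$. Moreover
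\begin{equation}\label{mass}
\int_{-\ell}^{\ell}\int_h^{3h}\mu^\nu\,dt\,dx\le m,
\end{equation}
with $m$ independent of $\nu$.

\subsection{The path of the shock}
We look for a shock $t=\theta(x)$ with speed $W=e^{q}$, where
\begin{equation}\label{ode}
\theta'=e^{-q},\qquad q'=\Lambda\,\mu^\nu(x,\theta),
\end{equation}
and $\Lambda$ is a large constant. The integral of $\mu^\nu$ along a given curve need not be bounded as $\nu\to0$. The next lemma selects a curve along which it is.

\begin{lemma}\label{liouville}
Let $R>\Lambda m/h$, and let $q_*\ge0$ satisfy $2\ell e^{-q_*}\le h$. For every $\nu$, system \eqref{ode} has a solution with
\[
h\le\theta(-\ell)\le2h\qquad\text{and}\qquad q_*\le q(x)\le q_*+R+1\quad\text{for all }x .
\]
\end{lemma}

\begin{proof}
Consider the solutions whose values at $x=-\ell$ lie in $\mathcal A=[h,2h]\times[q_*,q_*+R]$. For each of them $q$ is nondecreasing, $q$ is constant outside $[-\ell,\ell]$, and $h\le\theta\le3h$ on $[-\ell,\ell]$.

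Suppose that all of them have $q(\ell)>q_*+R+1$. Then each $q$ crosses the interval $J=[q_*+R,q_*+R+1]$, so that
\[
\int_{-\ell}^{\ell}\Lambda\,\mu^\nu(x,\theta(x))\,\mathbf 1_J(q(x))\,dx=1 .
\]
The vector field in \eqref{ode} has zero divergence in $(\theta,q)$, so its flow preserves area. Integrating the last identity over $\mathcal A$ and using \eqref{mass}, we get
\[
hR\le\int_{-\ell}^{\ell}\int_h^{3h}\int_J\Lambda\,\mu^\nu(x,\theta)\,dq\,d\theta\,dx\le\Lambda m .
\]
This contradicts the choice of $R$.
\end{proof}

\subsection{The state behind the shock}\label{sec:behind}
Take the solution given by Lemma \ref{liouville} and put $U_+(x)=V^\nu(x,\theta(x))$. Since $\theta'\le1$, we have $|U_+'|\le\mu$, where $\mu=\mu^\nu(x,\theta(x))$. Define $f(x)$ by \eqref{speed} with $W=e^q$, and $\hat U(x)$ by \eqref{shock}. If $q_*$ is large, then $f\ge f_0$, where $f_0$ is the constant of Lemma \ref{lemAB}.

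By \eqref{speed} and \eqref{ode},
\[
\frac{f'}{f}=\Big(1+\frac af\Big)\Big(2\Lambda\mu+\Big(\log\frac{\tau_+}{p_+}\Big)'\Big).
\]
The last term here, and all the terms in \eqref{lin} that contain derivatives of $U_+$, are bounded by $C_0\mu$. The constant $C_0$ depends only on $\gamma$ and the range of $V$; note that $B$ is bounded and that $c/p\le c_+/p_+$. For $\Lambda\ge C_0$ we thus have $\Lambda\mu\le f'/f\le6\Lambda\mu$. Lemma \ref{lemAB} now gives
\[
\frac{\hat c\,\hat u'-|\hat p'|}{\hat p}\ge\big((A_0-1)\Lambda-3C_0\big)\mu,\qquad
\Big(\frac{\Lambda}{2\gamma}-C_0\Big)\mu\le\hat s'\le7\Lambda\mu ,
\]
with $A_0>1$.

We fix $\Lambda$ so large that both lower bounds are nonnegative, then we fix $R$, and we choose $q_*$ last. Then $(\theta,\hat U)$ is a sweep. Since $\Lambda\mu=q'$, it satisfies
\begin{equation}\label{firstsweep}
e^{q_*}\le W\le e^{q_*+R+1},\qquad W(\ell)\ge e^{\Lambda}W(-\ell),\qquad v\le7(R+1).
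\end{equation}

Let $U^\nu$ equal $V^\nu$ for $t<\theta(x)$, and the solution of Proposition \ref{propsweep} for $t\ge\theta(x)$. The jump along the curve is an admissible shock. On $[-\ell,\ell]$ we have $U^\nu=V^\nu$ for $t<h$. For $t\ge4h$ the state $U^\nu$ is static there, with nondecreasing entropy.

\subsection{Passing to the limit}\label{sec:limit}
We now write $\theta^\nu$ for the curve. For fixed $q_*$, the functions $U^\nu$ take values in a fixed compact subset of $\{\tau,p>0\}$. Their variation in $x$ is bounded uniformly in $t$ and $\nu$, and they are bounded in $BV_{\rm loc}$ as functions of $(x,t)$. Along a subsequence, $U^\nu\to U$ almost everywhere and $\theta^\nu\to\theta$ locally uniformly, with $e^{-q_*-R-1}\le\theta'\le e^{-q_*}$.

Let $\eta$ be a test function supported in the interior of $I\times[0,\infty)$. The Rankine--Hugoniot conditions hold exactly on the curve, so
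\begin{equation}\label{error}
\big\langle Q(U^\nu)_t+F(U^\nu)_x,\eta\big\rangle=\iint_{t<\theta^\nu(x)}\eta\,\mathcal E^\nu,
\qquad \mathcal E^\nu=Q(V^\nu)_t+F(V^\nu)_x .
\end{equation}
The function $V$ is a solution in a neighborhood of $\operatorname{supp}\eta\cap\{t\le\theta(x)\}$. There $\mathcal E^\nu\to0$ as distributions. Since $|\mathcal E^\nu|\le C|DV|*\omega_\nu$, the convergence also holds weakly as measures.

Replace the indicator function of $\{t<\theta^\nu\}$ by a continuous cutoff which equals $1$ for $t\le\theta-2\delta$ and $0$ for $t\ge\theta-\delta$. Letting $\nu\to0$ and then $\delta\to0$, we see that the upper limit of the modulus of \eqref{error} is at most a constant times
\[
|DV|\big(\operatorname{supp}\eta\cap\{t=\theta(x)\}\big).
\]
This number is zero if $q_*$ is large. Indeed, on a Lipschitz curve the measure $DV$ reduces to its jump part. A jump of $V$ along this curve satisfies $W[Q]=[F]$ with $W\ge e^{q_*}$. This forces $[Q]=0$ once $e^{q_*}$ exceeds the Lipschitz constant of $F\circ Q^{-1}$ on the range of $Q(V)$. Hence $U$ solves \eqref{euler}.

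The entropy inequality follows in the same way. The distribution $s(U^\nu)_t$ is the sum of a nonnegative measure on the shock and of $\mathbf 1_{\{t<\theta^\nu\}}\,s(V^\nu)_t$, and $s(V^\nu)_t\to s(V)_t\ge0$.

Thus $U$ is a BV solution on $I\times[0,T]$. On $[-\ell,\ell]$ it agrees with $V$ for $t<h$, and it is static with nondecreasing entropy for $t\ge4h$. This proves part (i).

\section{Proof of Theorem \ref{thmL} parts (ii)--(iv)}\label{sec:rest}
By part (i), applied with $T/2$, it suffices to start from a static state with nondecreasing entropy. We extend this entropy by constants and mollify it. It is then smooth, nondecreasing, and constant outside $[-\ell,\ell]$, where now $\ell=L+1$.

All the solutions constructed below are exact. The bounds on their range, their variation and their duration do not depend on the mollification. The mollification can therefore be removed at the end by Helly's theorem.

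\subsection{Proof of Theorem \ref{thmL} part (ii)}
Let $U_+$ be a static state with $s_+'\ge0$. We send a forward shock into it with the pressure ratio
\[
f(x)=f_*\exp\Big(\tfrac13\big(s_+(\ell)-s_+(x)\big)\Big),\qquad f_*\ge f_0 .
\]
The state $\hat U$ and the speed $W$ are given by \eqref{shock} and \eqref{speed}, and $\theta(-\ell)$ is the starting time. Here $f'/f=-s_+'/3$ and $\tau_+'/\tau_+=s_+'$, so \eqref{lin} becomes
\[
\frac{|\hat p'|}{\hat p}=\frac{s_+'}{3},\qquad
\frac{\hat c\,\hat u'}{\hat p}=\Big(B-\frac A3\Big)s_+',\qquad
\hat s'=\Big(1-\frac E3\Big)s_+' .
\]
By Lemma \ref{lemAB} this is a sweep, and $0\le\hat s'\le\big(1-\frac1{6\gamma}\big)s_+'$. By Proposition \ref{propsweep}, after a time $4\ell/W_0$ the state on $[-\ell,\ell]$ is again static with nondecreasing entropy. The variation of the entropy has been multiplied by at most $1-\frac1{6\gamma}$.

We repeat this $N\ge1$ times, with $N$ so large that the variation falls below $\varepsilon$. The number $N$ does not depend on $f_*$.

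Let $c_0$ be the least sound speed in the initial static state. By \eqref{speed} the first sweep has $W_0\ge c_0\sqrt{f_*/2}$. The static state left by any sweep has $c>W_0$, and the next shock is faster than the sound speed ahead of it. So this lower bound for $W_0$ holds for all later sweeps too. For large $f_*$ the total time is therefore as small as we wish. This proves part (ii).

\subsection{Proof of Theorem \ref{thmL} part (iii)}
Let $\gamma<\frac53$, so that the number $\bar g$ in Lemma \ref{lemG} is less than $1$. Fix $1<f_1<f_2<1/\bar g$, and carry out the preceding construction with $\varepsilon=\sigma(f_2)-\sigma(f_1)>0$.

The last shock travels in the opposite direction. Applying the symmetry $(x,u)\mapsto(-x,-u)$, we may describe it as a forward shock running into a static state with $s_+'\le0$. Define $f(x)\in[f_1,f_2]$ by
\[
\sigma(f(x))=\sigma(f_1)+s_+(-\ell)-s_+(x).
\]
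Since $\sigma'>0$ on $(1,\infty)$, the function $f$ is smooth and nondecreasing. Thus $\hat p'\ge0$, and $\hat s$ is constant by \eqref{shock}.

Put $g=1/f=p_+/\hat p$. By \eqref{reflect}, the velocity behind the shock can be written as
\[
\hat u=u_+-\sqrt{\hat p\hat\tau}\,\psi(g),\qquad \sqrt{\hat p\hat\tau}=\hat p^{\,\zeta}e^{\hat s/2}.
\]
We differentiate, with $p_+$, $u_+$ and $\hat s$ constant, and use $\hat c\sqrt{\hat p\hat\tau}=\sqrt\gamma\,\hat p$. The result is
\[
\hat c\,\hat u'=G(g)\,\hat p',\qquad G(g)=\sqrt\gamma\,\big(g\psi'(g)-\zeta\psi(g)\big).
\]
By Lemma \ref{lemG}, $G(g)>1$, so we again have a sweep. It satisfies the same lower bound for $W_0$ as the earlier ones. The static state it leaves behind has constant entropy and is therefore constant. This proves part (iii).

\subsection{Proof of Theorem \ref{thmL} part (iv)}
Let $s_*$ be the entropy of a constant state reached in part (iii). The function $\sigma$ maps $(1,\infty)$ onto $(0,\infty)$. Hence one shock crossing the interval raises the entropy to any larger value. Part (iv) then follows from the next lemma.

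\begin{lemma}\label{lemconst}
Any constant state can be driven in finite time to any other constant state with the same entropy. This holds in the Lagrangian frame, and in the Eulerian frame if $\gamma\ne3$.
\end{lemma}

\begin{proof}
Suppose two states lie on an arc of a simple wave curve along which the characteristic speed does not vanish. Prescribe a slow passage from one state to the other at the end of the interval where these characteristics enter. The straight characteristics then cross the interval without meeting. So each of the two states can be driven to the other.

Call two states equivalent if they are joined by finitely many such arcs. The two families of arcs, $u\mp\Pi=\text{const}$, are transversal in the half-plane of states $(u,\cs)$. In the Lagrangian frame both speeds are nonzero. The equivalence classes are then open, so there is only one.

In the Eulerian frame the same argument applies in each of the three sectors cut out by the lines $u=\pm\cs$. On each of these lines one speed is nonzero, and the corresponding arcs cross the line transversally because $\gamma\ne3$. Again there is only one class.
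\end{proof}

\section{Proof of Theorem \ref{thmE}}\label{sec:euler}
We pass to the mass coordinate and apply Section \ref{sec:first} with $I=\RR$. We take $\ell$ so large that $[-\ell,\ell]$ contains all the particles which initially lie in $0\le y\le L$. We will show that, for large $\Lambda$ and $q_*$, the flow carries every wave out through $y=L$.

\subsection{The state on the far left}
Fix $\nu$ and put $t_1=\theta(-\ell)+4\ell e^{-q_*}$. In $D\cap\{x\le-\ell\}$ the entropy is constant. By \eqref{invariants}, $u\pm\Pi$ is constant along the corresponding characteristics there. Let $\Gamma$ be the characteristic $dx/dt=-c$ issuing from $(-\ell,\theta(-\ell))$, and consider a point to the left of $\Gamma$ with $t\ge t_1$.

Followed to the right, its characteristic $dx/dt=-c$ meets $\del D$ where $x\le-\ell$. Its characteristic $dx/dt=c$ meets $x=-\ell$ at a time later than $t_1$, where Proposition \ref{propsweep} (c) applies. At such a point, therefore,
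\[
u-\Pi=w_-:=\hat u(-\ell)-\hat\Pi(-\ell),\qquad
u+\Pi=w_+:=\hat u(\ell)+\Pi\big(\hat p(\ell),\hat s(-\ell)\big).
\]
So $U^\nu$ equals a constant $U^\nu_\infty$ to the left of $\Gamma$ for $t\ge t_1$. For these times the Eulerian speed of $\Gamma$ is
\begin{equation}\label{flush}
u_\infty-\cs_\infty=\tfrac14\big((3-\gamma)w_++(\gamma+1)w_-\big).
\end{equation}

By \eqref{shock} and \eqref{speed}, for large $q_*$,
\begin{equation}\label{size}
C_1^{-1}W\le\hat u\le C_1W,\qquad \hat\Pi\le C_1W,
\end{equation}
where $C_1$ depends only on $\gamma$ and the range of $V$. With \eqref{firstsweep} this gives
\[
w_+\ge C_1^{-1}e^\Lambda W(-\ell),\qquad |w_-|\le2C_1W(-\ell).
\]
We fix $\Lambda$ so large that the speed \eqref{flush} is at least $W(-\ell)$, and hence at least $e^{q_*}$.

\subsection{Proof of Theorem \ref{thmE} part (i)}
The equation $\tau_t=u_x$ is linear, so $U^\nu$ satisfies it exactly for $t>\nu$. Hence $U^\nu$ has an Eulerian position function $y^\nu$. We normalize it to agree with that of $V$ at $(0,h/2)$. In what follows, $C$ denotes constants that do not depend on $\nu$ or $q_*$.

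The curve $\Gamma$ starts at a position $y^\nu\ge-C$ and moves with the Eulerian speed $u-\cs$. By Proposition \ref{propsweep} (b), \eqref{firstsweep} and \eqref{size}, we have $|u-\cs|\le Ce^{q_*}$. At time $t_1$ its position is therefore still at least $-C$. After that it moves to the right with speed at least $e^{q_*}$. It has passed $y=L$ by the time $2h+Ce^{-q_*}$, which is less than $T$ for large $q_*$.

Thus, at time $T$, $U^\nu=U^\nu_\infty$ wherever $y^\nu\le L$. Along a subsequence $U^\nu_\infty$ converges, and $y^\nu$ converges locally uniformly to the position function of the limit $U$. In Eulerian coordinates, $U$ is a BV solution which equals $U_0$ on $[0,L]$ at $t=0$ and is constant on $[0,L]$ at $t=T$.

\subsection{Proof of Theorem \ref{thmE} part (ii)}
The state just reached has $u>0$. A contact discontinuity carried through the interval changes its entropy to any desired value. Lemma \ref{lemconst} completes the proof.

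\section{Proof of Theorem \ref{thmI}}\label{sec:isen}
Isentropic flow corresponds to $s\equiv0$. Proposition \ref{propsweep} applies with $\hat s\equiv0$, and static states are now constant. We repeat Section \ref{sec:first}, mollifying $(\tau,u)$. Only Section \ref{sec:behind} has to be changed, because the shock relations are now
\[
\hat p-p_+=W^2(\tau_+-\hat\tau),\qquad \hat u-u_+=W(\tau_+-\hat\tau).
\]
As $W\to\infty$ we have $\hat p/W^2\to\tau_+$, $\hat\tau\to0$ and $\hat c/W\to\infty$, uniformly on the range of $V$. Differentiating, with $W=e^q$ and $\hat\tau'=-\hat p'/\hat c^2$, we find
\[
\Big(1-\frac{W^2}{\hat c^2}\Big)\hat p'=2(\hat p-p_+)q'+p_+'+W^2\tau_+',\qquad
\hat u'=\frac{\hat p-p_+}{W}\,q'+u_+'+W\tau_+'+\frac{W\hat p'}{\hat c^2}.
\]
Recall that $|U_+'|\le Cq'/\Lambda$. For large $\Lambda$ and $q_*$ it follows that
\[
0\le\frac{\hat p'}{\hat p}\le3q',\qquad \frac{W\hat u'}{\hat p}\ge\frac{q'}{2},\qquad \hat c\ge6W .
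\]
These inequalities imply \eqref{sweep}, for every $\gamma>1$.

The limit is taken as in Section \ref{sec:limit}, with the energy inequality in place of $s_t\ge0$. This gives a constant state at time $T$ in the Lagrangian frame. The bounds \eqref{size} still hold, and the argument of Section \ref{sec:euler} then requires only that $3-\gamma>0$ in \eqref{flush}. This gives the Eulerian statement. In both frames Lemma \ref{lemconst} leads on to any constant state.

\section{Definitions and properties of auxiliary functions}\label{sec:aux}
\subsection{The functions $\psi$ and $M$}
We use the relations $\gamma(1-a)=1+a$ and $\zeta=a/(1+a)$. Note that $\gamma<\frac53$ means $a<\frac14$, and $\gamma<2$ means $a<\frac13$. For all $f>0$,
\begin{equation}\label{dpsi}
\psi'(f)=\frac{\sqrt{1-a}\,(f+2a+1)}{2(f+a)^{3/2}},\qquad
\psi''(f)=-\frac{\sqrt{1-a}\,(f+4a+3)}{4(f+a)^{5/2}}.
\end{equation}
Put $M(f)=\sqrt{f\phi(f)}$, so that $M\ge1$ for $f\geq1$. Across a shock, $\sqrt{p\tau}=M(f)\sqrt{p_+\tau_+}$ and $c/p=c_+/(p_+M(f))$. As in \cite{cej},
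\begin{equation}\label{reflect}
\psi(f)=-M(f)\,\psi(1/f).
\end{equation}

\subsection{The functions $A$, $B$ and $E$}
The coefficients in \eqref{lin} are
\[
A(f)=\frac{\sqrt\gamma\,f\psi'(f)}{M(f)},\qquad B(f)=\frac{\sqrt\gamma\,\psi(f)}{2M(f)},\qquad
E(f)=f\sigma'(f)=\frac{a(f-1)^2}{\gamma(1+af)(f+a)}.
\]

\begin{lemma}\label{lemAB}
On $[1,\infty)$ the functions $A$ and $B$ are bounded, and $0\le E<1/\gamma$. If $\gamma<2$, there are constants $f_0>1$ and $A_0>1$ such that
\[
A\ge A_0,\qquad B-\frac A3\ge\frac13,\qquad E\ge\frac1{2\gamma}\qquad\text{for }f\ge f_0 .
\]
\end{lemma}

\begin{proof}
The bounds $0\le E<1/\gamma$ and the limit $E\to1/\gamma$ as $f\to\infty$ are clear from the formula. By \eqref{dpsi}, both $A$ and $B$ tend to $1/(2\sqrt\zeta)$. This limit exceeds $1$ exactly when $\gamma<2$, and $B-A/3\to1/(3\sqrt\zeta)>\frac13$.
\end{proof}

For a fixed state ahead, a compression overtaking the shock reflects a rarefaction exactly when $A(f)>1$. Expanding both sides shows that
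\[
A(f)^2-1=\frac{(f-1)^2\big((1-3a)f-4a^2\big)}{4(f+a)^2(1+af)} .
\]
The root $4a^2/(1-3a)$ is the endpoint $\bar x$ of the transition curve in \cite[Section 7.3]{cej}. For $\gamma\ge2$ we have $A(f)<1$ for all $f>1$.

\subsection{The function $G$}
\begin{lemma}\label{lemG}
Let $G(g)=\sqrt\gamma\,\big(g\psi'(g)-\zeta\psi(g)\big)$ and $\bar g=2a(2a+1)/(1-a)$. If $\gamma<\frac53$, then $\bar g<1$ and $G>1$ on $[\bar g,1)$. If $\gamma\ge\frac53$, then $G<1$ on $(0,1)$.
\end{lemma}

\begin{proof}
We have $G(1)=1$, and \eqref{dpsi} gives
\[
G'(g)=\sqrt\gamma\,\big(g\psi''(g)+(1-\zeta)\psi'(g)\big)
=\frac{(1-a)(g-1)(g-\bar g)}{4\sqrt{1+a}\,(g+a)^{5/2}} .
\]
Moreover $1-\bar g=(1-4a)(1+a)/(1-a)$. Both claims follow from the sign of $G'$.
\end{proof}

The number $\bar g$ is the root denoted by $\bar q$ in \cite[Section 10.3]{cej}.

\end{document}
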